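# The two-dimensional nonlinear stochastic heat equation at criticality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the scaling limit of $\partial_t u=\frac12\Delta u+\beta_\varepsilon\sigma(u)\xi_\varepsilon$ on $\mathbb R^2$ in the critical window, for nonnegative solutions and arbitrary Lipschitz constants. The limit depends on $\sigma$ only through the offset $c=\lim_{u\to\infty}(\sigma(u)-u)$. For $c=0$ it is the critical Stochastic Heat Flow. For $0<c<\infty$ it is a new measure-valued process, which has an explicit Laplace functional and can die out in finite time. For $c=+\infty$ it is zero. For $c<0$ the level $|c|$ is a threshold: data below it follow the heat equation, and data above it give a shifted Stochastic Heat Flow.

## 1. Introduction

Fix $\varphi\in C_c^\infty(\mathbb R^2)$ with $\varphi\ge0$ and $\int\varphi=1$. Let $\xi_\varepsilon$ be space-time white noise convolved in space with $\varepsilon^{-2}\varphi(\cdot/\varepsilon)$. Its spatial covariance is $R_\varepsilon=\varepsilon^{-2}R(\cdot/\varepsilon)$, where $R=\varphi*\varphi(-\cdot)$. We study the Itô equation

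$$\partial_t u^\varepsilon=\tfrac12\Delta u^\varepsilon+\beta\,\sigma(u^\varepsilon)\,\xi_\varepsilon,\qquad \beta^2=\frac{4\pi}{L}\Big(1+\frac{\theta+\theta_\varphi}{L}\Big),\qquad L=\log\varepsilon^{-2}. \tag{1.1}$$

Here $\theta\in\mathbb R$ is fixed, and $\theta_\varphi=2\gamma_{\rm Euler}-2\log2+2\iint R(x)\log|x-y|R(y)\,dx\,dy$. In this normalization, $\sigma(u)=\lambda u$ has its phase transition at $\lambda=1$ [BC, CSZ1].

### Previous results

For the linear critical problem, Caravenna, Sun and Zygouras [CSZ2] constructed the critical Stochastic Heat Flow (SHF) from directed polymers. Tsai [Ts] proved that (1.1) with $\sigma(u)=u$ converges to it. Surendranath [Su] and Drillick, Hou and Parekh [DHP] enlarged its domain of attraction. All these models are linear flows.

For nonlinear $\sigma$, Dunlap and Gu [DGu] described the pointwise statistics by a forward-backward SDE when $\mathrm{Lip}(\sigma)<1$. Dunlap and Graham [DG1] extended this to "$L^2$-subcritical" nonlinearities, which in particular satisfy $\limsup|\sigma(u)/u|<1$. They suggested that the transition is governed by the growth of $\sigma$ and not by its regularity. In this regime the field has a deterministic limit and Gaussian fluctuations [Tao, DG2]. Analogues for long-range noise appear in [DHL, CD].

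At and above criticality, Dunlap and Mukherjee [DM] found the pointwise law for the additive-multiplicative equation. To my knowledge, the limit of the field at criticality has not been identified for nonlinear $\sigma$.

### Results

Throughout, $u_0\ge0$ is bounded and uniformly continuous, and we assume:

**(H)** $\sigma:[0,\infty)\to[0,\infty)$ is Lipschitz, $\sigma(0)=0$, $\sigma>0$ on $(0,\infty)$, and $\liminf_{u\to\infty}\sigma(u)/u>0$.

Write $G_t$ for the heat kernel and semigroup of $\frac12\Delta$, and $Z_{s,t}(dx,dy)$ for the SHF with parameter $\theta$. Given $0<t_1<\dots<t_n=t$ and $\phi_j\in C_c^+(\mathbb R^2)$, define for $0\le r\le t$

$$\mathcal Y_r=\sum_{j:\,t-t_j\le r}Z_{t-t_j,r}(\phi_j\otimes\cdot),\qquad M_r=\mathcal Y_r(1)-\sum_{j:\,t-t_j\le r}\|\phi_j\|_1. \tag{1.2}$$

Then $M$ is a continuous martingale. We write $[M]$ for its quadratic variation. (Such martingales are studied in [Ch, Na].)

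**Theorem 1.** *Assume (H), and suppose that $c=\lim_{u\to\infty}(\sigma(u)-u)$ exists in $[-\infty,\infty]$. As $\varepsilon\to0$, the process $(u^\varepsilon_t(x)\,dx)_{t>0}$ converges in finite-dimensional distributions, for the vague topology, to the following limit.*

1. *If $c=+\infty$, the limit is $0$.*
2. *If $0<c<\infty$, the limit is the process $X$ characterized by*
$$E\exp\Big(-\sum_jX_{t_j}(\phi_j)\Big)=E\exp\Big(-\mathcal Y_t(u_0)-cM_t-\frac{c^2}2[M]_t\Big). \tag{1.3}$$
3. *If $c=0$, the limit is $Z_{0,t}(u_0\otimes\cdot)$.*
4. *If $-\infty<c<0$ and $u_0\ge|c|$, the limit is $|c|\,dx+Z_{0,t}((u_0-|c|)\otimes\cdot)$.*
5. *If $-\infty\le c<0$ and $u_0\le|c|$, the limit is $G_tu_0\,dx$.*

We call $X$ the *branching SHF*. It has mean $G_tu_0\,dx$.

**Theorem 2.** *For each $t>0$ there is $K_t<\infty$, independent of $c$, $u_0$ and $\phi\in C_c^+$, such that the branching SHF satisfies*

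$$Ee^{-X_t(\phi)}\ge\exp\Big(-\int u_0\,\min\{G_t\phi,\,K_t/c\}\,dx\Big).$$

*In particular, $P(X_t=0)\ge\exp(-K_t\|u_0\|_1/c)$.*

The SHF is almost surely strictly positive [CT], so $X$ is not an SHF of any parameter. Hence, among nonlinearities that have an offset, the limit is the SHF for all initial data if and only if $c=0$.

Theorem 1 confirms that growth locates the transition. If $\sigma(u)/u\to\lambda$, the limit is deterministic for $\lambda<1$ and zero for $\lambda>1$. At $\lambda=1$, however, bounded perturbations matter:

| $\sigma(u)$ | limit |
|---|---|
| $u-\log(1+u)$ | heat equation |
| $u+100ue^{-u}$ | SHF |
| $u+u/(1+u)$ | branching SHF |
| $u+\log(1+u)$ | zero |

For constant initial data the classification is complete. The one case that Theorem 1 leaves open is $-\infty<c<0$ with $u_0$ taking values on both sides of $|c|$.

### Method and inputs

The decoupling flow $\partial_qH=\frac12H\,\partial_b^2H$ of [DGu, DG1] has the blow-up profiles $(b^2+2cb)/(1-q)$ and $(b-|c|)_+^2/(1-q)$. Heuristically, the offset selects one of them. We use the martingale and the exponential scale of those papers, but not their estimates, which degenerate at criticality.

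Instead we observe the solution at a random space-time point. This gives a one-sided form of the forward-backward SDE from first-moment bounds alone. A travelling subsolution of the decoupling flow then controls the pointwise law. Finally, an exponential duality transfers this information to the field. The duality is modelled on Mytnik's [My], with the logistic drift of the dual process removed by a Girsanov transform.

For fixed $\varepsilon$ we use standard facts. The mild solution is unique and nonnegative, has moments bounded on $[0,T]\times\mathbb R^2$, and is monotone in its initial data [CH]. We also use two results on the linear equation.

**(T)** [Ts] The fundamental solution of (1.1) with $\sigma(u)=u$ converges in law to $Z$, vaguely and locally uniformly in $s\le t$. The second-moment formula for $Z$ gives

$$\operatorname{Var}Z_{0,t}(\phi\otimes1)=4\pi\iint_{s,r>0,\ s+r<t}\|G_s\phi\|_2^2\,\mathsf j(r)\,ds\,dr,\qquad \mathsf j(r)=\int_0^\infty\frac{r^{v-1}e^{\theta v}}{\Gamma(v)}\,dv. \tag{1.4}$$

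**(B)** [GQT] For each $n$, the operator $\mathcal H=-\frac12\Delta-\beta^2\sum_{i<j}R_\varepsilon(x_i-x_j)$ on $L^2(\mathbb R^{2n})$ is bounded below, uniformly for small $\varepsilon$.

We usually drop the superscript $\varepsilon$ from $u$. Constants $C$ do not depend on $\varepsilon$, which is always small.

## 2. Preliminary estimates

Call a family of nonnegative solutions *admissible* if its initial data are $\mathcal F_0$-measurable, have bounded moments for each $\varepsilon$, and satisfy $\sup_{\varepsilon,x}Eu^\varepsilon_0(x)<\infty$. The last bound persists in time, because $E[u_t\mid\mathcal F_s]=G_{t-s}u_s$.

For deterministic $\psi$, Itô's isometry and $\int R_\varepsilon=1$ give

$$E\Big|\beta\int_0^t\langle\psi_s,\sigma(u_s)\xi_\varepsilon\rangle\,ds\Big|^2\le\int_0^t\|\psi_s\|_2^2\;\beta^2\sup_xE\sigma(u_s(x))^2\,ds. \tag{2.1}$$

**Lemma 2.1.** *For an admissible family, $E|u_t(x)-u_t(y)|\le CL^{-1/4}$ whenever $t\ge\sqrt L\,\varepsilon^2$ and $x-y\in\operatorname{supp}R_\varepsilon$.*

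*Proof.* Put $\tau=\sqrt L\varepsilon^2$, $v=u_{t-\tau}$ and $\gamma=\beta^2\mathrm{Lip}(\sigma)^2\|R_\varepsilon\|_\infty$. The function $\Psi_s=E[u_{t-\tau+s}^{\otimes2}\mid\mathcal F_{t-\tau}]$ satisfies

$$\Psi_s\le(G_sv)^{\otimes2}+\gamma\int_0^sG_{s-r}^{\otimes2}\Psi_r\,dr.$$

Iterating gives $\Psi_\tau\le e^{\gamma\tau}(G_\tau v)^{\otimes2}$. Since $\gamma\tau\le CL^{-1/2}$, conditional Cauchy–Schwarz yields

$$E|u_t(x)-G_\tau v(x)|\le(e^{\gamma\tau}-1)^{1/2}\,EG_\tau v(x)\le CL^{-1/4}.$$

Finally, $\|G_\tau(x-\cdot)-G_\tau(y-\cdot)\|_1\le CL^{-1/4}$. ∎

**Lemma 2.2.** *There is $\lambda_0>0$ such that, for constant data $b$ and every $T$,*

$$\int_0^Te^{-\lambda_0t}E\big[\sigma(u_t(0))^2-(u_t(0)-b)^2\big]dt\ \ge\ \frac1L\int_0^Te^{-\lambda_0t}E\sigma(u_t(0))^2\,dt. \tag{2.2}$$

*If $\sigma(u)\le u+C_0$ and $u_0$ is bounded, then*

$$\sup_{t\le T,\,x}\beta^2E\sigma(u_t(x))^2\le C. \tag{2.3}$$

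*Proof.* Let $f(t)=E\sigma(u_t(0))^2$. By stationarity in space, $E(u_t(0)-b)^2\le\int_0^t\kappa(r)f(t-r)\,dr$, where

$$\kappa(r)=\beta^2(G_{2r}*R_\varepsilon)(0)\le\beta^2\min\{C\varepsilon^{-2},(4\pi r)^{-1}\}.$$

For a large fixed $\lambda_0$,

$$\int_0^\infty e^{-\lambda_0r}\kappa(r)\,dr\le\frac{\beta^2}{4\pi}(L-\log\lambda_0+C)\le1-\frac1L.$$

This proves (2.2).

Let $\bar z$ be the linear solution with data $1$. For it, the left side of (2.2) is at most $1/\lambda_0$. By the Feynman–Kac formula, $E\bar z_t(0)^2$ increases in $t$. Hence (2.2) on $[0,T+1]$ gives (2.3) for $\bar z$.

In general, $E(u_t+C_0)^{\otimes2}$ is a bounded subsolution of the integral equation solved by $(\|u_0\|_\infty+C_0)^2E\bar z_t^{\otimes2}$. That equation has a nonnegative kernel, so (2.3) follows. ∎

Let $z_r(x)$ and $M^\varepsilon_r$ be the prelimit versions of (1.2), built from a noise **independent of $u$**. Thus $z$ solves the linear equation, and $\phi_j$ is added to it at time $t-t_j$. Put

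$$Q_r=\beta^2z_r\,(R_\varepsilon*z_r),\qquad\text{so that}\qquad[M^\varepsilon]_t=\int_0^t\!\!\int Q_r\,dx\,dr.$$

**Lemma 2.3.**

(a) *$EQ_r(x)\le Ce^{-|x|}$.*

(b) *$E(M^\varepsilon_t)^4+E[M^\varepsilon]_t^2\le C$. If $n=1$, $t=\tau\le1$ and $\phi_1=\tau^{-1}\psi(\cdot/\sqrt\tau)$ for a fixed $\psi\in C_c^+$, then $C$ does not depend on $\tau$.*

(c) *$E\sup_{r\le t,\,\rho\le1}\big(\rho^{7/8}\|G_\rho z_r\|_2^2\big)^4\le C$.*

(d) *For bounded continuous $f$, $(\langle z_t,f\rangle,M^\varepsilon_t,[M^\varepsilon]_t)\Rightarrow(\mathcal Y_t(f),M_t,[M]_t)$.*

*Proof.* For (a)–(c) it suffices to estimate the solution started from one function $\phi$ at time $0$.

(a) With independent Brownian motions $B,B'$ started at $x$,

$$Ez_r(x)^2=E\Big[\phi(B_r)\phi(B'_r)\exp\Big(\beta^2\int_0^rR_\varepsilon(B_s-B'_s)\,ds\Big)\Big].$$

Use $\phi(y)\phi(y')\le Ce^{-|y+y'|}$, the independence of $B+B'$ and $B-B'$, and (2.3). This gives $\beta^2Ez_r(x)^2\le Ce^{-|x|}$, and (a) follows by Cauchy–Schwarz.

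(b) We use Davies' conjugation argument [Da]. For $v\in\mathbb R^{2m}$, the $m$-particle operator satisfies $e^{v\cdot x}\mathcal He^{-v\cdot x}=\mathcal H+v\cdot\nabla-|v|^2/2$, and $v\cdot\nabla$ is antisymmetric. Also $Ez_r^{\otimes m}=e^{-r\mathcal H}\phi^{\otimes m}$. Applying (B) and summing over $v\in\{\pm\mu\}^{2m}$ gives

$$\|e^{\mu|x|_1}Ez_r^{\otimes m}\|_2\le C_me^{C_m(1+\mu^2)r}\,\|e^{\mu|x|_1}\phi^{\otimes m}\|_2. \tag{2.4}$$

By Cauchy–Schwarz, $E\|z_r\|_1^4$ is at most $\mu^{-4}$ times the right side with $m=4$. Take $\mu=1$, or $\mu=\tau^{-1/2}$ in the rescaled case, and apply the Burkholder–Davis–Gundy inequality.

(c) By (2.4) with $m=8$, for $r\le t+1$,

$$E\|G_\rho z_r\|_2^8=\int\prod_{i=1}^4G_{2\rho}(x_{2i-1}-x_{2i})\,Ez_r^{\otimes8}(x)\,dx\le C\|G_{2\rho}\|_2^4\le C\rho^{-2}.$$

For $r\in[j\rho,(j+1)\rho]$ we have $\|G_{2\rho}z_r\|_2\le\|G_{(j+2)\rho-r}z_r\|_2$, and the right side is a submartingale in $r$. Doob's inequality, summed over $j$, gives $E\sup_{r\le t}\|G_{2\rho}z_r\|_2^8\le C\rho^{-3}$. Multiply by $\rho^{7/2}$ and sum over dyadic $\rho$.

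(d) For each summand $z^j$ of $z$, the process $e^{-r/2}\langle z^j_r,\cosh x_1+\cosh x_2\rangle$ is a nonnegative martingale. So the mass outside a large ball is small in probability, uniformly in $r$ and $\varepsilon$. By (T), the pair of continuous martingales $(E[\langle z_t,f\rangle\mid\mathcal F_r],M^\varepsilon_r)_{r\le t}$ therefore converges in law in the uniform topology. Continuous martingales that converge in law do so jointly with their brackets [JS, §VI.6]. ∎

## 3. The pointwise law

**Proposition 3.1.** *Let $u^\varepsilon$ be admissible. Let $p=(\mathsf t,\mathsf x)$ be an independent random point with a fixed density on $(0,\infty)\times\mathbb R^2$. Suppose that $u^\varepsilon(p)\Rightarrow U$ along a sequence $\varepsilon\to0$.*

(a) *If $\liminf_{u\to\infty}(\sigma(u)-u)\ge-a$ with $a\ge0$, then $EU\le a$.*

(b) *If $\sigma(u)-u$ is bounded above, then $E[\sigma(U)^2-U^2]\le-(EU)^2$.*

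### 3.1 A one-sided forward-backward equation

**Lemma 3.2.** *There are a set $\mathcal D\subset[0,1)$, containing $0$ and with countable complement, and a process $(V_q)_{q\in\mathcal D}$ with $V_0=U$, continuous in probability on $\mathcal D\setminus\{0\}$, with the following properties. Put*

$$\mathcal G_q=\sigma(V_r:r\ge q),\qquad Y_q=E[\sigma(U)^2\mid\mathcal G_q].$$

*Then $V_q=E[U\mid\mathcal G_q]$, both $Y_q$ and $E[U^2\mid\mathcal G_q]$ are almost surely finite, and*

$$\int_0^1E[e^{-V_q}Y_q]\,dq\le2. \tag{3.1}$$

*Moreover, let $F,\omega\ge0$ be continuous, with $F''\ge\omega$ as distributions. For $q_1<q_2$ in $\mathcal D$ and $A\in\mathcal G_{q_2}$,*

$$E[F(V_{q_1});A]\ge E[F(V_{q_2});A]+\frac12\int_{q_1}^{q_2}E[\omega(V_q)Y_q;A]\,dq. \tag{3.2}$$

*Proof.* Let $N_r(t,x)=E[u_t(x)\mid\mathcal F_{(t-r)_+}]$, which equals $G_ru_{t-r}(x)$ for $r\le t$. All fields are set to zero at negative times. Define

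$$T_q=\varepsilon^{2(1-q)},\qquad V^\varepsilon_q=N_{T_q}(p)\quad(0<q<1),\qquad V_0^\varepsilon=u(p).$$

Given $p$, this is a nonnegative martingale as $q$ decreases, with bounded mean. Events of the form $\{\mathsf t\le o(1)\}$ contribute $o(1)$ below.

*Step 1: compactness.* The functions $q\mapsto Ee^{-V_q^\varepsilon}$ are monotone, so they converge pointwise along a subsequence. Let $\mathcal D$ consist of $0$ and the continuity points of the limit. For $q'<q''$ and $w=V^\varepsilon_{q'}-V^\varepsilon_{q''}$,

$$E\big[e^{-V^\varepsilon_{q''}}(e^{-w}-1+w)\big]=Ee^{-V^\varepsilon_{q'}}-Ee^{-V^\varepsilon_{q''}}.$$

Together with tightness, this shows that for $q\in\mathcal D\setminus\{0\}$,

$$\lim_{\eta\to0}\limsup_{\varepsilon\to0}\sup_{|q'-q|\le\eta}E\big[|V^\varepsilon_{q'}-V^\varepsilon_q|\wedge1\big]=0. \tag{3.3}$$

A diagonal argument and (3.3) give a finite-dimensional limit $(V_q)_{q\in\mathcal D}$ with the stated continuity. By Fatou's lemma, $E[V_{q'}\mid\mathcal G_q]\le V_q$ for $q'<q$.

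*Step 2: insensitivity to shifts.* Let $q\in\mathcal D\setminus\{0\}$. We claim that

$$N_r(p+d)-V_q^\varepsilon\to0\quad\text{in probability}, \tag{3.4}$$

uniformly over $r\in[T_q/2,T_q]$ and deterministic $d=(d_0,d_1)$ with $|d_0|+|d_1|^2\le LT_q$.

Put $r'=L^2T_q=T_{q+o(1)}$. The laws of $p+d$ and $p$ differ by $o(1)$ in total variation. By (3.3), we may therefore replace $N_r(p+d)$ by $N_{r'+d_0}(p+d)$, and $V^\varepsilon_q$ by $N_{r'}(p)$. These two quantities are averages of the same field $u_{\mathsf t-r'}$, against kernels at $L^1$ distance $O(L^{-1/2})$. This proves (3.4).

*Step 3: the quadratic variation.* In the variable $q$, the quadratic variation of $V^\varepsilon$ has density

$$A_q^\varepsilon=\beta^2LT_q\iint G_{T_q}(y)G_{T_q}(y')R_\varepsilon(y-y')\,\sigma(u_{\mathsf t-T_q}(\mathsf x+y))\,\sigma(u_{\mathsf t-T_q}(\mathsf x+y'))\,dy\,dy'.$$

Since $4\pi TG_T^2=G_{T/2}$ and $T_q\gg\varepsilon^2$, the $y$-marginal of the kernel is $G_{T_q/2}+o(1)$ in $L^1$.

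Fix $\lambda>0$ and write $f_\lambda(b)=\min\{\sigma(b)^2,\lambda b\}=\lambda b-g(b)$. By (H), $g$ is Lipschitz and compactly supported. Moreover,

$$\sigma(b)\sigma(b')\ge\min\{f_\lambda(b),f_\lambda(b')\}\ge f_\lambda(b)-C_\lambda|b-b'|.$$

By Lemma 2.1, up to an error that vanishes in $L^1$,

$$A_q^\varepsilon\ge\lambda N_{T_q/2}(\mathsf t-T_q/2,\mathsf x)-\int G_{T_q/2}(y)\,g\big(u(p+(-T_q,y))\big)\,dy.$$

Let $\Psi\ge0$ be a bounded continuous function of finitely many $V_r$ with $r\ge q$, and let $\Psi^\varepsilon(p)$ be its prelimit version. By (3.4), uniformly over the shifts of Step 2,

$$E[\Psi^\varepsilon(p)g(u(p+d))]=E[\Psi^\varepsilon(p+d)g(u(p+d))]+o(1)=E[\Psi g(U)]+o(1).$$

These shifts carry all but $o(1)$ of the mass of $G_{T_q/2}$. For the linear term we use (3.4) and Fatou's lemma. We obtain

$$\liminf_{\varepsilon\to0}E[\Psi^\varepsilon A_q^\varepsilon]\ge E[\Psi f_\lambda(U)]+\lambda E[\Psi(V_q-U)].$$

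Both terms on the right are nonnegative, by Step 1.

*Step 4: Itô's formula.* Let $F\in C_b^2$ be convex. Let $\Phi\ge0$ be a bounded continuous function of finitely many $V_r$ with $r\ge q_2$. Apply Itô's formula to $F(V^\varepsilon_q)$, dropping the nonnegative contribution of the last time interval of length $\varepsilon^2$ if $q_1=0$. Fatou's lemma and Step 3 give

$$E[\Phi\,(F(V_{q_1})-F(V_{q_2}))]\ge\frac12\int_{q_1}^{q_2}E\big[\Phi F''(V_q)\big(f_\lambda(U)+\lambda(V_q-U)\big)\big]\,dq. \tag{3.5}$$

Take $\Phi=1$ and $F(b)=e^{-b}$, and let $\lambda\to\infty$. This proves (3.1), and shows that $V_q=E[U\mid\mathcal G_q]$ for almost every $q$. Since $EV_q$ is monotone, the identity holds on all of $\mathcal D$.

By (3.1), $Y_q$ is finite for values of $q$ arbitrarily close to $1$, hence for all $q\in\mathcal D$. The same holds for $E[U^2\mid\mathcal G_q]$, because (H) gives $b^2\le C(1+\sigma(b)^2)$.

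Finally, take compactly supported continuous $\omega_n\uparrow\omega$, and set $F_n(b)=\int(y-b)_+\omega_n(y)\,dy$. Letting $\lambda\to\infty$ in (3.5) and approximating $1_A$ by $\Phi$ gives (3.2) for $(F_n,\omega_n)$. Add Jensen's inequality for the convex function $F-F_n$, and let $n\to\infty$. ∎

Since $\int_0^1dq/(1-q)=\infty$ and the $V_q$ are tight, (3.1) provides a sequence $\bar q_k\uparrow1$ in $\mathcal D$ with

$$(1-\bar q_k)Y_{\bar q_k}\to0\quad\text{in probability}. \tag{3.6}$$

*Proof of Proposition 3.1(b).* Taking $F(b)=b^2$ in (3.2) gives $E[U^2\mid\mathcal G_q]\ge V_q^2+qY_q$. Let $W=\sigma(U)^2-(U-EU)^2$. Its positive part is integrable, and

$$E[W\mid\mathcal G_q]\le(1-q)Y_q-(V_q-EU)^2.$$

Hence $EW\le E\min\{(1-q)Y_q,\,E[W_+\mid\mathcal G_q]\}$. By (3.6) and uniform integrability, the right side tends to $0$ along $\bar q_k$. So $EW\le0$, which is the claim. ∎

### 3.2 A travelling subsolution

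We turn to part (a). Fix $a'>a$. By (H), there is $\delta_0>0$ with $\sigma(b)^2\ge\delta_0(b-a'/2)$ for all $b\ge0$. Taking conditional expectations, with $\delta=\delta_0a'/2$,

$$Y_q\ge\delta\quad\text{on }\{V_q\ge a'\}. \tag{3.7}$$

**Lemma 3.3.** *Let $q_0<q_1$ lie in $\mathcal D$. Let $F\in C^1([q_0,q_1]\times[0,\infty))$ satisfy $0\le F\le C(1+b^2)$ and vanish for $b\le a'$. Suppose that $\omega=2\partial_qF/(F\vee\delta)$ is bounded and that $0\le\omega\le\partial_b^2F$. If $Y_{q_0}\ge F(q_0,V_{q_0})$, then $Y_{q_1}\ge F(q_1,V_{q_1})$.*

*Proof.* Let $A_0=\{E[U^2\mid\mathcal G_{q_1}]\le N\}$ and $W_q=(F(q,V_q)-Y_q)_+$. Fix $q\in\mathcal D\cap[q_0,q_1]$, and set $A=A_0\cap\{W_q>0\}$.

Partition $[q_0,q]$ by points $r_i\in\mathcal D$. Apply (3.2) on $[r_i,r_{i+1}]$ to $F(r_i,\cdot)$ and $\omega(r_i,\cdot)$, sum over $i$, and let the mesh tend to zero. The limit is justified because $V$ is continuous in probability and the variables $V_r^21_A$ are uniformly integrable. We get

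$$E[Y_q;A]\ge E[F(q_0,V_{q_0});A]\ge E[F(q,V_q);A]+\frac12\int_{q_0}^qE\big[\omega\,(Y_r-F\vee\delta);A\big]\,dr,$$

where $\omega$ and $F$ in the integral are evaluated at $(r,V_r)$.

Where $\omega\ne0$, (3.7) gives $Y_r-F\vee\delta\ge-W_r$. Thus $E[W_q;A_0]\le C\int_{q_0}^qE[W_r;A_0]\,dr$. Apply Grönwall's inequality and let $N\to\infty$. ∎

Say that $\mathsf P(r,s)$ holds if, for some $q\in\mathcal D$,

$$(1-q)Y_q\ge(V_q-r)_+^2+s(V_q-r)_+\quad\text{almost surely}.$$

The next lemma moves the front $r$ to the left. The step size does not depend on $\delta$ or on how close $q$ is to $1$.

**Lemma 3.4.** *Let $0<s_*\le1\le s_0$ and $0<h\le h_0:=e^{-4}s_*^2/(16(2+s_0))$. Suppose that $\mathsf P(r,s)$ holds, with $r-h\ge a'$ and $s_*+2h\le s\le s_0$. Then $\mathsf P(r-h+\eta,\,s-2h)$ holds for every $\eta>0$.*

*Proof.* Let $S$ be large and $\alpha=1/S$. For $x\ge0$ put

$$w=\sqrt x,\qquad m(x)=\Big(\frac w{1+w}\Big)^\alpha,\qquad\ell(x)=x\,m(x).$$

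With $\gamma=\alpha/(2(1+w))$ we have $xm'=\gamma m$ and $x\gamma'\ge-\gamma/2$. Hence $\ell'=m(1+\gamma)$, and

$$\ell''\ge\frac{\alpha m}{4x(1+w)},\qquad\ell'(0)=0,\qquad0\le\ell'\le1,\qquad0\le x-\ell\le\alpha w. \tag{3.8}$$

The last bound uses $1-m\le\alpha\log(1+1/w)$.

Let $q_0$ witness $\mathsf P(r,s)$, and use the time variable $\tau=\log\frac{1-q_0}{1-q}\in[0,S]$. Choose $S$ so that the endpoint $q_1$ lies in $\mathcal D$. Define

$$s_\tau=s-2\alpha h\tau,\qquad x=(b-r+\alpha h\tau)_+,\qquad K=x^2+s_\tau\ell(x),\qquad F=\frac K{1-q}.$$

By (3.8),

$$0\le\partial_\tau K=\alpha h\big(2(x-\ell)+s_\tau\ell'\big)\le\alpha h(2+s_0)(1+w). \tag{3.9}$$

Put $\hat K=K\vee\delta(1-q)$. For $x>0$,

$$\omega=\frac{2}{1-q}\cdot\frac{K+\partial_\tau K}{\hat K},\qquad\partial_b^2F=\frac{2+s_\tau\ell''}{1-q}.$$

So $\omega$ is bounded, and $\omega\le\partial_b^2F$ follows from $\partial_\tau K\le\frac12s_*\ell''\hat K$. By (3.8), (3.9) and the choice of $h_0$, it suffices to show that

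$$\frac mx\,\hat K\ge\frac{e^{-4}s_*}{2}(1+w)^2. \tag{3.10}$$

If $m\ge e^{-2}$, then $mK/x=m(x+s_\tau m)\ge e^{-4}s_*(1+x)$, which gives (3.10).

If $m<e^{-2}$, then $w/(1+w)<e^{-2S}$, so $w\le1$ and $m/x\ge1/(w(1+w))\ge e^{2S}/4$. Also $\hat K\ge\delta(1-q_0)e^{-S}$. So (3.10) holds once $S$ is large.

Since $\ell\le x$, we have $Y_{q_0}\ge F(q_0,V_{q_0})$. Lemma 3.3 now gives $(1-q_1)Y_{q_1}\ge x^2+s'\ell(x)$, with $x=(V_{q_1}-r+h)_+$ and $s'=s-2h$. If $S$ is so large that $s_0\alpha\le\eta^{3/2}$, then for $x\ge\eta$,

$$x^2+s'\ell(x)\ge x^2+s'x-\eta x\ge(x-\eta)^2+s'(x-\eta).\qquad∎$$

*Proof of Proposition 3.1(a).* Choose $r_0\ge a'+1$ such that $\sigma(b)\ge b-a'$ for $b\ge r_0$. Then $\mathsf P(r_0,s_0)$ holds at $q=0$, with $s_0=2(r_0-a')$.

Fix $s_*\in(0,1]$. For large $n$, apply Lemma 3.4 $n$ times, with $h=(s_0-s_*)/(2n)$ and $\eta=s_*/(2n)$. This gives $\mathsf P(r,s_*)$ with $r=a'+s_*$.

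Next apply Lemma 3.3 to $F=(b-r)_+^2/(1-q)$. It shows that $(1-q)Y_q\ge(V_q-r)_+^2$ for all $q\in\mathcal D$ near $1$. By (3.6) and uniform integrability, $EU=\lim_kEV_{\bar q_k}\le a'+s_*$. Let $s_*\downarrow0$ and $a'\downarrow a$. ∎

## 4. Duality, and the case $0\le c<\infty$

Take either $\zeta=-1$ and $c\in[0,\infty)$, or $\zeta=i$ and $c\in(-\infty,0]$. Define

$$\Phi_s=\exp\Big(\zeta\sum_{t_j<s}\langle u_{t_j},\phi_j\rangle+\zeta\langle u_s,z_{t-s}\rangle+\zeta cM^\varepsilon_{t-s}-\frac{c_+^2}{2}[M^\varepsilon]_{t-s}\Big).$$

Since $M^\varepsilon\ge-\sum_j\|\phi_j\|_1$, we have $|\Phi_s|\le C$. The process $\Phi$ is continuous at each $t_j$, and $\Phi_t=\exp(\zeta\sum_j\langle u_{t_j},\phi_j\rangle)$.

**Lemma 4.1.** *For any admissible $u$,*

$$E\Phi_t-E\Phi_0=\frac{\zeta^2\beta^2}{2}\int_0^tE\Big[\Phi_s\iint R_\varepsilon(x-y)\,z_{t-s}(x)z_{t-s}(y)\,\Gamma(u_s(x),u_s(y))\,dx\,dy\Big]ds, \tag{4.1}$$

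*where $\Gamma(b,b')=\sigma(b)\sigma(b')-(b+c)(b'+c)+c_+^2$.*

*Proof.* Consider a step $[s,s+h]$ between consecutive times $t_j$, and put $r=t-s-h$. Let $\Phi^*$ be $\Phi_{s+h}$ with $\langle u_{s+h},z_r\rangle$ replaced by $\langle u_s,G_hz_r\rangle$.

Conditionally on $z$, apply Itô's formula to the martingale $\eta\mapsto\langle u_{s+\eta},G_{h-\eta}z_r\rangle$. This expresses $E\Phi_{s+h}-E\Phi^*$ as a bracket term with coefficient $\sigma(b)\sigma(b')$.

Conditionally on $u$, apply it to the martingale $\eta\mapsto\langle G_{h-\eta}u_s,z_{r+\eta}\rangle+cM^\varepsilon_{r+\eta}$, together with $[M^\varepsilon]_{r+\eta}$. This expresses $E\Phi_s-E\Phi^*$ in the same way, with coefficient $(b+c)(b'+c)-c_+^2$.

Subtract, sum over the steps, and let $h\to0$ with $\varepsilon$ fixed. Dominated convergence applies, by the moment bounds for $u$ and the spatial decay in the proof of Lemma 2.3(a). ∎

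Suppose now that $\sigma(u)-u\to c\in\mathbb R$, and set $k(b)=\Gamma(b,b)$. Then $k$ is continuous, and for every $\eta>0$,

$$|k(b)|\le C_\eta+\eta b. \tag{4.2}$$

So the variables $k(u^\varepsilon_s(x))$ are uniformly integrable. Since $\sigma(b)-b$ is bounded and $\sigma$ is Lipschitz,

$$\Gamma(b,b')-\frac{k(b)+k(b')}2=\frac{(b-b')^2-(\sigma(b)-\sigma(b'))^2}{2}=O(|b-b'|).$$

Lemmas 2.1 and 2.3(a), and the independence of $u$ and $z$, turn (4.1) into

$$E\Phi_t-E\Phi_0=\frac{\zeta^2}2\int_0^tE\big[\Phi_s\langle k(u_s),Q_{t-s}\rangle\big]\,ds+O(L^{-1/4}). \tag{4.3}$$

*Proof of Theorem 1, cases 2 and 3.* Let $p$ have density proportional to $1_{[0,t]}(s)e^{-|x|}$. By Lemma 2.3(a), the integral in (4.3) is bounded by $CE|k(u(p))|$.

Proposition 3.1(a) with $a=0$ shows that $u(p)\to0$ in probability. Since $c\ge0$, we have $k(0)=0$, and hence $E|k(u(p))|\to0$. Therefore $E\Phi_t-E\Phi_0\to0$.

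By Lemma 2.3(d) and boundedness, $E\Phi_0$ converges to the right side of (1.3). The random measures are tight, because their means are bounded. So convergence of the Laplace functionals proves both the existence of $X$ and convergence to it. By (2.1) and (2.3), the mean is preserved in the limit.

For $c=0$ the limit is the same as for $\sigma(u)=u$. By (T), this is $Z_{0,t}(u_0\otimes\cdot)$, since the part of $u_0$ outside a large ball contributes little in mean. ∎

## 5. Negative offset

Let $0\le a<\infty$ with $c\le-a$, and put $k(b)=\sigma(b)^2-(b-a)^2$. For $c=-a$ this is the function $k$ of Section 4. In every case $k_+(b)=o(b)$.

In the setting of Proposition 3.1, uniform integrability of $k_+(u(p))$, Fatou's lemma and part (b) give

$$\limsup_{\varepsilon\to0}Ek(u(p))\le Ek(U)\le-(EU-a)^2. \tag{5.1}$$

Let $\bar u$ be the solution with constant data $a$, driven by the same noise as $u$.

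*Proof of Theorem 1, case 5.* Take $a=\|u_0\|_\infty$. By (2.2) and (5.1),

$$\frac1L\int_0^TE\sigma(\bar u_s(0))^2\,ds\to0.$$

By monotonicity and (H), $\sigma(u)\le C\bar u\le C(1+\sigma(\bar u))$. So (2.1) gives $\operatorname{Var}\langle u_t,\phi\rangle\to0$. ∎

In case 4 the pointwise limit is not zero, so we rely on cancellation in space-time averages of $k(u)$.

**Lemma 5.1.** *If $c=-a\in(-\infty,0)$ and $u_0\ge a$, then $\int_Bk(u)\to0$ in $L^1$ for every bounded space-time rectangle $B$.*

*Proof.* Fix $T$ and a spatial rectangle $J$. Let $p$ have density proportional to $e^{-\lambda_0s}$ on $[0,T]\times J$, and let $(U,\bar U)$ be a subsequential limit of $(u(p),\bar u(p))$.

By (2.2), $Ek(\bar u(p))\ge0$, so (5.1) forces $E\bar U=a$. Also $U\ge\bar U$ by monotonicity, and $EU\le a$ by Proposition 3.1(a). Hence $U=\bar U$. By (4.2), $E|k(u(p))-k(\bar u(p))|\to0$, so it suffices to treat $\bar u$.

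For $I=[s_1,s_2]\subset[0,T]$, set

$$\Xi_I=\int_{I\times J}e^{-\lambda_0s}k(\bar u_s(x))\,ds\,dx,\qquad\hat\Xi_I=E[\Xi_I\mid\mathcal F_{s_1}].$$

We claim that $E(\hat\Xi_I)_+\to0$. If not, then along a subsequence the events $A_\varepsilon=\{\hat\Xi_I>0\}$ satisfy $\inf_\varepsilon E[\Xi_I;A_\varepsilon]>0$. By uniform integrability, $P(A_\varepsilon)$ is bounded below. Under $P(\cdot\mid A_\varepsilon)$, the family $\bar u_{s_1+\cdot}$ is therefore admissible. Applying (5.1) to it gives a contradiction.

Over any partition of $[0,T]$, (2.2) gives $\sum_IE\hat\Xi_I\ge0$. Combined with the claim, this yields $E|\hat\Xi_I|\to0$ for every $I$.

Now split $I$ into $m$ equal intervals $I_j$. By (4.2), $k$ is a bounded function plus a function of size at most $\eta b$. Orthogonality of martingale differences gives

$$E\Big|\Xi_I-\sum_j\hat\Xi_{I_j}\Big|\le C_\eta m^{-1/2}+C\eta.$$

Thus $\Xi_I\to0$ in $L^1$. To remove the weight, approximate $e^{\lambda_0s}$ uniformly by step functions. ∎

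*Proof of Theorem 1, case 4.* Let $a=|c|$ and $\zeta=i$. The weight $Q$ in (4.3) oscillates at small scales. To handle this, we average over translations of $u$ relative to $z$.

For $d=(d_0,d_1)\in[0,\delta]^3$, let $u^d_s(x)=u_{s+d_0}(x+d_1)$. Define $\Phi^d$ from $u^d$ and the same $z$. Then (4.3) holds for $u^d$, uniformly in $d$.

Let $\mathcal K_N$ be the set of $f\ge0$ with $\|f\|_1\le N$ and $\|G_\rho f\|_2^2\le N\rho^{-7/8}$ for all $\rho\le1$. There is a function $w_N(\delta)$, tending to $0$ as $\delta\to0$, such that

$$E|\langle u^d_s-u_s,f\rangle|\le w_N(\delta)\qquad(s\le t,\ f\in\mathcal K_N), \tag{5.2}$$

uniformly in $\varepsilon$. Indeed, the mean is controlled by the uniform continuity of $u_0$. By (2.1) and (2.3), the variance is at most

$$C\int_0^\delta\|G_\rho f\|_2^2\,d\rho+C\int_0^t\|G_{\rho/2+d_0}(\cdot-d_1)-G_{\rho/2}\|_1^2\,\|G_{\rho/2}f\|_2^2\,d\rho.$$

This is uniformly small, because $\rho^{-7/8}$ is integrable at $0$.

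Take $N$ so large that every $\phi_j\in\mathcal K_N$. Let $\Omega_N$ be the event that $z_r\in\mathcal K_N$ for all $r\le t$. By Lemma 2.3(c) and Doob's inequality, $P(\Omega_N^c)\le C/N$. On $\Omega_N$, (5.2) gives $E[|\Phi_s^d-\Phi_s|\mid z]\le Cw_N(\delta)$ for all $s\in[0,t]$.

Using (4.2) and Lemma 2.3(a),(b), we obtain

$$E\int_0^t|\Phi^d_s-\Phi_s|\,\langle|k(u_s^d)|,Q_{t-s}\rangle\,ds\le C\eta+C_\eta\big(w_N(\delta)+N^{-1/2}\big).$$

So in (4.3) for $u^d$ we may replace $\Phi^d$ by $\Phi$ on both sides, with an error of this size. After averaging over $d$, the remaining integral is bounded by

$$C\int_0^t\!\!\int e^{-|x|}\,E\Big|\delta^{-3}\int_{(s,x)+[0,\delta]^3}k(u)\Big|\,dx\,ds.$$

This tends to $0$ with $\varepsilon$, by Lemma 5.1 and dominated convergence. Letting $\varepsilon\to0$, $\delta\to0$, $N\to\infty$ and $\eta\to0$, in that order, gives $E\Phi_t-E\Phi_0\to0$.

Now $\Phi_0=\exp\big(i\langle u_0-a,z_t\rangle+ia\sum_j\|\phi_j\|_1\big)$. Let $\tilde u$ solve the linear equation with data $u_0-a$. Lemma 4.1 applies to $\tilde u$ with $c=0$ and $\Gamma=0$, and shows that

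$$E\Phi_0=E\exp\Big(i\sum_j\langle a+\tilde u_{t_j},\phi_j\rangle\Big).$$

We may multiply all the $\phi_j$ by any positive constant. By (T) and Lévy's continuity theorem, $\sum_j\langle u_{t_j},\phi_j\rangle$ therefore has the asserted limit law. This gives convergence of the Laplace functionals. ∎

## 6. Extinction

*Proof of Theorem 2.* Let $u^\varepsilon$ solve (1.1) with offset $c\in(0,\infty)$. Put $\mathsf L_t(\phi)=Ee^{-X_t(\phi)}$, with $X_0=u_0\,dx$. This functional and its prelimit versions are uniformly Lipschitz on $L^1_+$, so their convergence extends to $L^1_+$.

For $\phi\in C_c^+$, form (1.2) with $n=1$ and terminal time $\tau$. Set

$$D_r=\exp\big(-cM_r-\tfrac{c^2}2[M]_r\big),\qquad S_\tau\phi(x)=E\big[D_\tau\,\mathcal Y_\tau(G_\tau(x-\cdot))\big].$$

The process $D$ and its prelimit version $D^\varepsilon$ are bounded martingales of mean one.

*Step 1: one step back in time.* The martingale $r\mapsto G_{2\tau-r}z_r(x)$ has nonpositive bracket with $D^\varepsilon$. Hence

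$$S^\varepsilon_\tau\phi:=E[D^\varepsilon_\tau G_\tau z_\tau]\le G_{2\tau}\phi.$$

By Lemma 2.3(b),(d), $S_\tau^\varepsilon\phi\to S_\tau\phi$ pointwise, and so in $L^1$.

For $t\ge2\tau$, apply the argument of Section 4 on $[t-\tau,t]$. Then apply Jensen's inequality, first for the probability $D^\varepsilon_\tau\,dP$ and then conditionally on $\mathcal F_{t-2\tau}$:

$$Ee^{-\langle u_t,\phi\rangle}=E\big[D_\tau^\varepsilon e^{-\langle u_{t-\tau},z_\tau\rangle}\big]+o(1)\ge Ee^{-\langle u_{t-2\tau},S^\varepsilon_\tau\phi\rangle}+o(1).$$

Therefore

$$\mathsf L_t(\phi)\ge\mathsf L_{t-2\tau}(S_\tau\phi),\qquad S_\tau\phi\le G_{2\tau}\phi. \tag{6.1}$$

*Step 2: subadditivity.* Let $X^\mu$ start from $\mu G_\tau(x-\cdot)$. By (1.3),

$$S_\tau\phi(x)=\lim_{\mu\downarrow0}\mu^{-1}E\big[1-e^{-X^\mu_\tau(\phi)}\big].$$

So $S_\tau$ is monotone and subadditive. It also commutes with translations.

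*Step 3: loss of height.* Fix $\psi\in C_c^+$ with $\sum_{j\in\mathbb Z^2}\psi(\cdot-j)=1$, and let $\psi_\tau=\tau^{-1}\psi(\cdot/\sqrt\tau)$. In this step, $M$ is the martingale associated with $\psi_\tau$. For small $\tau$, (1.4) gives

$$E[M]_\tau\ge2\pi\tau\|G_{\tau/2}\psi_\tau\|_2^2\int_0^\infty\frac{(\tau e^\theta/2)^v}{\Gamma(v+1)}\,dv\ge\frac{\kappa_0}{\log(1/\tau)}$$

for some $\kappa_0>0$.

Let $\gamma=c\mu\le1$ and $D=\exp(-\gamma M_\tau-\gamma^2[M]_\tau/2)$. Itô's formula gives $E[DM_\tau]=-\gamma E[D\,[M]_\tau]$. Using $e^y\ge1+y$ and Lemma 2.3(b),

$$\|S_\tau(\mu\psi_\tau)\|_1=\mu\big(1-\gamma E[D\,[M]_\tau]\big)\le\mu\Big(1-\frac{\kappa_0\gamma}{\log(1/\tau)}+C\gamma^2\Big).$$

Suppose that $\phi\in C_c^+$ and $\phi\le\Lambda/c$. Take $\tau=\Lambda^{-2}$ and $\mu=\Lambda\tau/c$, so that $\gamma=1/\Lambda$. For each $y$, the function $\phi$ is bounded by a finite sum of the functions $\mu\psi_\tau(\cdot-y-\sqrt\tau j)$. Apply Step 2 and average over $y\in[0,\sqrt\tau)^2$. This gives

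$$S_\tau\phi\le\tau^{-1}\|S_\tau(\mu\psi_\tau)\|_1\le\Lambda'/c,\qquad\Lambda':=\Lambda(1-4\Lambda^{-3/2}), \tag{6.2}$$

provided that $\Lambda\ge K_0$. Here $K_0\ge4$ does not depend on $c$. Note that

$$\Lambda'\ge\Lambda/2,\qquad(\Lambda')^{-1/2}\ge\Lambda^{-1/2}+2\tau. \tag{6.3}$$

*Step 4: iteration.* Let $K_t=\max\{K_0,2t^{-2}\}$. Iterate (6.1) and (6.2) as long as $\Lambda>K_t$. After each step, multiply the new function by a cutoff to restore compact support. This preserves both upper bounds and changes $\mathsf L$ by an arbitrarily small amount.

The iteration stops after finitely many steps. By (6.3), it uses a total time $s\le(K_t/2)^{-1/2}\le t$. So for every $\eta>0$ there is $\phi'\le\min\{G_s\phi,K_t/c\}$ with

$$\mathsf L_t(\phi)+\eta\ge\mathsf L_{t-s}(\phi')\ge e^{-\langle u_0,G_{t-s}\phi'\rangle}.$$

The last inequality is Jensen's. Since $G_{t-s}\phi'\le\min\{G_t\phi,K_t/c\}$, the first assertion follows. Letting $\phi\uparrow\infty$ gives the second. ∎

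*Proof of Theorem 1, case 1.* Fix $c'\in(0,\infty)$, and let $\sigma'(b)=\min\{\sigma(b),b+c'\}$, which has offset $c'$. Apply (4.1) to $u$ with $\zeta=-1$ and parameter $c'$. Since $\Phi\ge0$, replacing $\sigma$ by $\sigma'$ in $\Gamma$ can only decrease the right side.

By Proposition 3.1(a), $u(p)\to0$ in probability. So the decreased right side tends to $0$, exactly as in Section 4. By (1.3) and Theorem 2,

$$\liminf_{\varepsilon\to0}Ee^{-\langle u_t,\phi\rangle}\ge\exp\Big(-\int u_0\min\{G_t\phi,K_t/c'\}\,dx\Big).$$

The right side tends to $1$ as $c'\to\infty$. Hence $\langle u_t,\phi\rangle\to0$ in probability. ∎
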